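\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\len}{length}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
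\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\cEnd}{\mathcal End}
\newcommand{\gD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sD}{\mathsf D}
\newcommand{\sG}{\mathsf G}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\Bint}{B^{\mathrm{int}}}

\begin{document}

\title[Quantum geometric Langlands over the whole Hitchin base]{Quantum geometric Langlands correspondence in positive characteristic: the whole Hitchin base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Travkin constructed an equivalence between twisted $\cD$-modules of levels $c$ and $-1/c$, for $c\notin\Fp$, on the stack of rank $N$ bundles on a curve in characteristic $p$. It holds for large $p$ and over the locus of smooth spectral curves. We prove it for every odd $p$. We also extend it to the whole Hitchin base, nilpotent cone included, after localizing to stable connections, when the degree and the central weight are prime to $N$. Over the locus of integral spectral curves all degrees and weights are allowed.

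The main step compares two fibers of the Hodge degeneration. One is a form of the Frobenius twist of the other, and a count of degrees rules out any failure of duality along the singular Hitchin fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g>1$ over an algebraically closed field $k$, and let $\Bun$ be the stack of vector bundles of rank $N>1$ on it. The quantum geometric Langlands conjecture compares $\cD$-modules on $\Bun$ twisted by the $c$-th power of the determinant bundle with those twisted by its $(-1/c)$-th power. In characteristic $p$, for $c\notin\Fp$, a generic form of this statement was proved by Travkin \cite{T}, following the work of Bezrukavnikov and Braverman \cite{BB} on the case $c=0$.

Travkin's theorem has two restrictions. Both categories are localized to smooth spectral curves, and $p$ must exceed an unspecified bound depending on $N$ and $g$. In this paper we allow every odd $p$, and we continue the equivalence across singular, reducible and non-reduced spectral curves.

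\subsection{Twisted $\cD$-modules in characteristic $p$}
Assume that $k$ has characteristic $p>2$. We write $Z'$ for the Frobenius twist of $Z$, and $F\colon Z\to Z'$ for the relative Frobenius. Let $\omega$ be the canonical bundle of $C$, and put
\[
B=\bigoplus_{i=1}^NH^0(C,\omega^i),\qquad n=\dim B=N^2(g-1)+1,\qquad \nu=N(N-1)(g-1).
\]
The group $\Gm$ acts on the $i$-th summand with weight $i$. Let $B^\sm\subset\Bint\subset B$ be the loci of smooth and of integral spectral curves.

Let $\Loc$ be the stack of rank $N$ bundles with connection, and let $h_p\colon\Loc\to B'$ be the characteristic polynomial of the $p$-curvature. For $c\in k\setminus\Fp$, twisted $\cD$-modules of level $c$ on $\Bun$ are the same as sheaves on $\Loc'$ twisted by a certain $\Gm$-gerbe $\gD_c$ \cite[\S2.5 and Appendix A]{T}.

Let $\Loc^s_d$ be the open substack of stable connections on bundles of degree $p(d-\nu)$. There the gerbe is pulled back from the moduli space, so twisted sheaves decompose according to the weight of the scalar automorphisms. For $U\subset B$ open, we denote by
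\[
\mathcal C_c(d,w)_U
\]
the bounded derived category of coherent $\gD_c$-twisted sheaves of weight $w$ on $(\Loc^s_d\times_{B'}U')'$.

\subsection{Main result}
Call a pair $(U,d)$ \emph{admissible} if either $U=B$ and $d$ is prime to $N$, or $U=\Bint$ and $d$ is any integer.

\begin{thm}\label{main}
Let $p$ be any odd prime, let $c\in k\setminus\Fp$, and let $(U,d)$ and $(U,e)$ be admissible. There is an equivalence
\[
\mathcal C_c(d,e)_U\ \xrightarrow{\ \sim\ }\ \mathcal C_{-1/c}(e,-d)_U .
\]
Its kernel is a twisted maximal Cohen--Macaulay sheaf of rank one on the Frobenius twist of the correspondence $h_p(E_2)=c\cdot h_p(E_1)$. The kernel is flat over both factors, and over $B^\sm$ it is the one defined in \cite{T}.
\end{thm}

The prime $p$ may divide $N$. For $U=B$ no part of the Hitchin base is removed. For $U=\Bint$ stability is automatic, so the sum over $d$ and $e$ is an equivalence between the entire categories localized to $\Bint$. Its restriction to $B^\sm$ is \cite[Theorem 1.1]{T}, now for all odd $p$.

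\subsection{Earlier work on singular spectral curves}
Arinkin \cite{A} extended the Fourier--Mukai transform to compactified Jacobians of integral planar curves. Melo, Rapagnetta and Viviani \cite{MRV} treated fine compactified Jacobians of reduced planar curves. Groechenig \cite{Gr} used Arinkin's theorem to extend \cite{BB} to $\Bint$, and an extension of this kind at level $c$ is proposed in the introduction of \cite{T}. These results rest on Haiman's theorem on the isospectral Hilbert scheme, and in characteristic $p$ they require $p$ to be at least of the order of $n$.

In characteristic zero, Li \cite{Li} extended the Poincar\'e sheaf to part of the non-reduced locus. P\u adurariu and Toda \cite{PT} conjectured a duality for Higgs bundles over the whole base, and Toda \cite{To} proved it for reduced spectral curves with singularities of type $A$. We use none of these duality theorems, nor Haiman's theorem.

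\subsection{The Hodge degeneration}
Consider the moduli space of $\lambda$-connections. Its fiber at $\lambda=0$ is a moduli space of Higgs bundles on $C$. Its other fibers are, locally over $B'$, moduli spaces of Higgs bundles on $C'$. We extend the Poincar\'e sheaf $P$ over this family, at the price of quantizing the other factor. For $\lambda\neq0$ the extension is locally a sum of $p^n$ copies of the Frobenius twist $P'$.

A cycle measuring a defect of $P$ therefore occurs in both the general and the special fiber. Semicontinuity gives an inequality between the two degrees, and the powers of $p$ in it are incompatible unless the cycle dominates $B$. We apply this first to the Cohen--Macaulay property and then to orthogonality. The resulting duality for Higgs bundles is twisted to level $c$ in Section~\ref{sec:proof}, where a tangency argument for theta divisors removes the bound on $p$.

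Several ideas come from elsewhere. The two fibers of the Hodge family were compared, for cohomological purposes, in \cite{dCMSZ}. Azumaya algebras obtained by Hamiltonian reduction, and their relation to Haiman's bundle, appear in \cite{BFG}; Proposition~\ref{quant} is close to the local theory of \cite{BK}. Our charts are the classical separation of variables. Filtrations generated by cyclic vectors are used in \cite{A2}, and the dimension bound for the support of a composite kernel is from \cite{BM}. Over $\mathbb C$, related kernels are quantized in \cite{MSY}, with a different aim.

\subsection{Further questions}
Theorem~\ref{main} does not cover $p=2$ or $c\in\Fp$. Outside $\Bint$ it says nothing about unstable connections, or about degrees and weights sharing a factor with $N$. In the last case the moduli spaces are singular, and \cite{PT} suggests that the categories themselves must be modified.

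\section{The Hitchin fibration and its deformations}

We abbreviate ``maximal Cohen--Macaulay'' to MCM. An open subset is \emph{big} if its complement has codimension at least $2$. A sheaf of fixed weight on a $\Gm$-gerbe is regarded as a twisted sheaf on the base of the gerbe. On a smooth variety, twisted line bundles extend uniquely from big open subsets. Since $k$ is perfect, our statements for $C$ and for $C'$ are equivalent. We write $\sD(G)=\det R\Gamma(G)$.

\subsection{Spectral curves}
For $b\in B$, let $\Sigma_b\subset T^*C$ be given by $f_b=y^N+b_1y^{N-1}+\dots+b_N=0$. It has arithmetic genus $n$ and is smooth for general $b$. We view a Higgs bundle $(V,\varphi)$ with characteristic polynomial $f_b$ as a sheaf $G$ on $\Sigma_b$. Let $h\colon\cM\to B$ be the stack of Higgs bundles, and let $\cM_d$ be the part where $\chi(G)=d+1-n$, that is, $\deg V=d-\nu$. The open substack $\cM^\reg$ of invertible sheaves is smooth over $B$.

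\begin{lem}\label{base}
The cover $\Sigma_b\to C$ is generically \'etale for $b$ outside a subset of codimension at least $3$. The curve $\Sigma_b$ has no point of multiplicity greater than $2$ for $b$ outside a subset of codimension at least $2$.
\end{lem}

\begin{proof}
Choose three points of $C$ imposing independent conditions on each $H^0(\omega^i)$ with $2\le i\le N$. When $b_1$ is fixed, the discriminant of $f_b$ at each of these points is a nonzero polynomial in the values of $b_2,\dots,b_N$ there. This proves the first claim.

Suppose $\Sigma_b$ has multiplicity at least $3$ at a given point $z$ above $x\in C$. Then $\partial_yf_b(z)=0$, which is a nontrivial condition on $b_{N-1}$. Moreover the $2$-jet of $b_N$ at $x$ is determined by the other coefficients, which gives $3-h^0(\omega^{1-N}(3x))$ further conditions. This number is $3$, except that it is $2$ when $g=N=2$ and $x$ is a Weierstrass point. Letting $z$ vary proves the second claim.
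\end{proof}

\subsection{The $p$-Hitchin fibration}
For $t\in\bA^1$, let $T_t$ classify triples $(E,\nabla,\psi)$, where $(E,\nabla)\in\Loc$, the map $\psi\colon E\to E\otimes F^*\omega'$ is horizontal, and the $p$-curvature equals $t\psi$. The characteristic polynomial of $\psi$ descends to a point $b\in B'$. Cartier descent gives $T_0=\cM'$. For $t\ne0$ we have $T_t=\Loc$ and $h_p(E)=t\cdot b$. Let $T_{t,d}$ be the part where $\deg E=p(d-\nu)$.

The bundle $E$ is a sheaf on $\widetilde\Sigma_b=\Sigma'_b\times_{C'}C$. Let $T_t^\reg$ be the locus where this sheaf is invertible. Tensor product over $\widetilde\Sigma_b$ defines maps
\[
\mathsf a\colon T^\reg_t\times_{B'}T_{u}\to T_{t+u}.
\]
Call $\sigma\in T^\reg_t$ \emph{neutral} if it has degree zero on every irreducible component of $\widetilde\Sigma_b$. The next lemma is a form of results of \cite{Gr,CZ,HZ}.

\begin{lem}\label{neutral}
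Neutral objects form a stack that is smooth and surjective over $B'\times\bA^1$. Over the base of a family $\sigma$ of neutral objects, $G\mapsto\sigma\otimes F^*G$ is an isomorphism $\cM_d'\to T_{t,d}$ preserving stability and semistability.
\end{lem}

\begin{proof}
The stack $T^\reg$ classifies splittings of a gerbe on the curves $\Sigma'_b$. It is smooth over $B'\times\bA^1$ because $H^2(\Sigma'_b,\cO)=0$. Neutrality is an open condition. For fixed $b$, the values of $t$ attained by neutral objects thus form an open subgroup of $\mathbb G_a$, which must be all of it.

The inverse map is given by tensoring with $\sigma^{-1}$ and Cartier descent. The two maps match subobjects. Their degrees are multiplied by $p$, since the line bundle $\sigma$ is algebraically equivalent to zero.
\end{proof}

\subsection{$\lambda$-connections}
Let $\cY_e$ be the stack of $\lambda$-connections, with $\lambda\in\bA^1$ varying, on bundles of rank $N$ and degree $p(e-\nu)$. The $p$-curvature $\psi$ defines a map $\cY_e\to B'\times\bA^1$ \cite{LP}. Its fibers over $\bA^1$ are as follows.
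\begin{itemize}
\item For $\lambda\ne0$, the map $(E,\nabla)\mapsto(E,\lambda^{-1}\nabla,\psi)$ identifies the fiber with $T_{t,e}$ over $B'$, where $t=\lambda^{-p}$.
\item For $\lambda=0$ the fiber is $\cM_{e^+}$, where $e^+=pe-(p-1)\nu$. It maps to $B'$ by $F\circ h$.
\end{itemize}

\begin{lem}\label{flat}
The stacks $\cM_d$ and $\cY_e$ are local complete intersections. They are flat of relative dimension $n-1$ over $B$ and over $B'\times\bA^1$ respectively.
\end{lem}

\begin{proof}
This is well known, and we check that the usual argument works for all $p$. Filter a nilpotent Higgs bundle by the kernels of the powers of $\varphi$. Let $\mathfrak p\supset\mathfrak n$ be the sheaves of endomorphisms that preserve and that lower the filtration. Deformations of the filtered object are governed by the complex $\mathfrak p\to\mathfrak n\otimes\omega$. This map is generically onto, because the centralizer of a nilpotent matrix has dimension $\dim\mathfrak p/\mathfrak n$. So these objects form a smooth stack of dimension
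\[
\chi(\mathfrak n\otimes\omega)-\chi(\mathfrak p)=-\chi(\cEnd V)=n-1 .
\]
By scaling $\varphi$, all fibers of $h$ have dimension at most $n-1$. Lemma~\ref{neutral} gives the same bound for $\cY_e$.

Locally on $\Bun$, represent $R\Gamma(\cEnd E\otimes\omega)$ by a map of bundles $\partial\colon A^0\to A^1$. The $\lambda$-connections are the solutions of $\partial u=\lambda\,\mathrm{at}(E)$, where $\mathrm{at}(E)$ lifts the Atiyah class. The trace is a surjection $A^1\to\cO$, and it kills both sides if $\lambda=0$ or $p\mid\deg E$. One equation is thus redundant, and $\cM_d$ and $\cY_e$ are zero loci of expected dimensions $2n-1$ and $2n$. The bound on the fibers now gives both assertions.
\end{proof}

It follows that $\cM_d$ is integral. The image of $h|_{\cM_d}$ is open, $\Gm$-stable and contains $0$, so it is all of $B$. The generic fiber is a gerbe over a torsor under an abelian variety. Hence, for a smooth variety $S$ flat over $B$,
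\begin{equation}\label{functions}
\Gamma(S\times_B\cM_d,\cO)=\Gamma(S,\cO).
\end{equation}

\subsection{Moduli spaces}\label{moduli}
The semistable loci in $\cM_d$ and $\cY_e$ have GIT moduli spaces $M_d$ and $Y_e$. These are projective over $B$ and over $B'\times\bA^1$ \cite{La,dCZ}. Their formation commutes with flat base change, direct image from the stack preserves coherence, and $M_{e^+}\to Y_e|_{\lambda=0}$ is a finite universal homeomorphism \cite{Al}.

If $(U,d)$ is admissible, then $X=M_d|_U$ parametrizes stable objects. It is a smooth symplectic variety of dimension $2n$, projective and flat over $U$.

Fix $x\in C$. For the underlying bundle $V$ of a Higgs bundle or a $\lambda$-connection, put
\[
\Theta=\sD(V)^{-N}\otimes(\det V_x)^{\chi(V)} .
\]
This is proportional to the GIT polarization, so it defines a relatively ample $\mathbb Q$-line bundle on the moduli spaces. It is preserved by the isomorphism $\cM_d\to\cM_{d+N}$ sending $V$ to $V(x)$.

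\begin{lem}\label{theta}
On each geometric fiber, the isomorphism of Lemma~\ref{neutral} pulls $\Theta$ back to a class numerically equivalent to $p\Theta$.
\end{lem}

\begin{proof}
Complete curves in the moduli space lift to the stack after a finite cover. To compute degrees on them we may deform the line bundle $\sigma$ to $\cO$, and so take $E=F^*V$. Then $E_x=V_x$ and $R\Gamma(E)=R\Gamma(V\otimes F_*\cO_C)$. The bundle $F_*\cO_C$ has rank $p$ and degree $m=(p-1)(g-1)$. Therefore
\[
\deg\sD(E)=p\deg\sD(V)+m\deg V_x,\qquad \chi(E)=p\chi(V)+Nm .
\]
The terms containing $m$ cancel in $\deg\Theta$.
\end{proof}

\subsection{The Poincar\'e sheaf}
On a reduced planar curve, every torsion-free sheaf of rank one deforms to a line bundle \cite{AIK,MRV}. By Lemmas~\ref{base} and~\ref{flat}, $\cM^\reg$ is therefore big in $\cM$, and $\cM\times_B\cM$ is a normal local complete intersection. If one of $G_1,G_2$ is invertible, put
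\[
\langle G_1,G_2\rangle=\sD(G_1\otimes G_2)\otimes\sD(G_1)^{-1}\otimes\sD(G_2)^{-1}\otimes\sD(\cO).
\]
This pairing is bimultiplicative on line bundles. Let $P$ be its reflexive extension to $\cM\times_B\cM$, and $P_{d,e}$ the restriction of $P$ to $\cM_d\times_B\cM_e$. The sheaf $P_{d,e}$ has weights $(e,d)$.

The sheaf $P$ is symmetric, and invariant under scaling the Higgs fields. Twisting one argument by a line bundle from $C$ changes it by a line bundle from the other factor. In particular, its local properties depend on $d$ and $e$ only modulo $N$.

\subsection{Separation of variables}
Let $(U,d)$ be admissible and $X=M_d|_U$. For $z\in\Sigma_b$, let $\cO(z)$ be the dual of the ideal of $z$. Since $\Sigma_b$ is Gorenstein, these sheaves form a flat family.

Fix points $x_1,\dots,x_m\in C$ and integers $k_1,\dots,k_m$. Consider tuples $(b,z_1,\dots,z_n,w_1,\dots,w_m)$ with $b\in U$ such that:
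\begin{itemize}
\item the $z_i$ are distinct points of $\Sigma_b$, and the $n$ affine-linear equations $f_\beta(z_i)=0$ have $\beta=b$ as their only solution;
\item $w_j\in\Sigma_b$ lies above $x_j$, and $\Sigma_b\to C$ is \'etale at $w_j$;
\item the sheaf $\cO(z_1)\otimes\dots\otimes\cO(z_n)\otimes\cO(\sum k_jw_j)$ is a point of $X$.
\end{itemize}
They form a variety $S$, which we call a \emph{chart}. It has an \'etale map $z\colon S\to T^*C^n$ and a map $s\colon S\to X$. We write $\theta$ for the canonical one-form of any cotangent bundle, including the form on $X$ coming from $\cM=T^*\Bun$.

\begin{lem}\label{charts}
\begin{enumerate}
\item The map $s$ is \'etale, and $s^*\theta=z^*\theta$.
\item The images of the charts form an open set $X^\circ$ whose complement has codimension at least $3$.
\item Let $R$ be a Cohen--Macaulay stack over $B$. Let $G$ be an $R$-flat family of pure sheaves on the corresponding spectral curves, with full support. Then the sheaf $\bigotimes_iz_i^*G$ on $S\times R$ is an MCM sheaf on $S\times_BR$. For $R=\cM$ we have
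\begin{equation}\label{chartP}
s^*P\cong\bigotimes_iz_i^*G\otimes\bigotimes_j(w_j^*G)^{k_j}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Over $B^\sm$, twisting by $\cO(z)$ adds $z^*\theta$ to the canonical form of $\cM$; see \cite{BB} and \cite[\S4.3]{T}. (This fixes our sign in $\cM=T^*\Bun$.) The sections $\cO_\Sigma$ and $w_j$ contribute nothing, because they project to fixed points of $\Bun$ and of $C$. So $s^*\theta=z^*\theta$. Then $s^*d\theta$ is nondegenerate, and $s$ is \'etale.

(2) Suppose $\Sigma_b\to C$ is generically \'etale, and consider a stable sheaf $\cO(z_1)\otimes L$ with $L$ invertible. As $\Sigma_b$ is reduced and $\omega^N$ is globally generated, general points $z_2,\dots,z_n$ satisfy the first condition above. Every line bundle on $\Sigma_b$ has the form $\cO(\sum k_jw_j)$. Thus our sheaf lies in $X^\circ$.

If $\Sigma_b$ has only double points, a stable sheaf is the direct image of a line bundle on one of finitely many connected partial normalizations \cite{Ba}. Those of colength at most $1$ give sheaves of the above form. The others give families of dimension at most $n-2$.

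The complement of $X^\circ$ therefore has codimension at least $2$ in the fibers over such curves, and is empty over $B^\sm$. It has codimension at least $1$ in the other generically \'etale fibers. Now apply Lemma~\ref{base} and flatness.

(3) The tensor product is an \'etale pullback of $G^{\boxtimes n}$. So it is $R$-flat, with Cohen--Macaulay fibers of dimension $n$. Let $\beta\colon R\to B$ be the given map. The sheaf is killed by the $f_\beta(z_i)$, and these generate the ideal of $S\times_BR$. This proves the first claim. Formula \eqref{chartP} holds by the definition of the pairing where $G$ is invertible, and both sides are reflexive.
\end{proof}

\section{Differential operators and the quantized Poincar\'e sheaf}

Fix an admissible pair $(U,d)$ and let $X=M_d|_U$. For a smooth variety $Q$, let $\cD_Q$ be the $k[\lambda]$-algebra of crystalline differential operators with commutators multiplied by $\lambda$. Through the central elements $f^p$ and $\xi^p-\lambda^{p-1}\xi^{[p]}$, it is a locally free algebra on $T^*Q'\times\bA^1$. It equals $F_*\cO_{T^*Q}$ at $\lambda=0$ and is Azumaya for $\lambda\ne0$ \cite[\S\S2.2--2.3]{T}. For a chart $S$, let $\cW$ be the pullback of $\cD_{C^n}$ to $S'\times\bA^1$.

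\subsection{Quantization of the moduli space}

\begin{prop}\label{quant}
There are an open neighborhood $\Omega$ of $U'\times\{0\}$ in $U'\times\bA^1$ and a locally free algebra $\cA$ on $\cX=X'\times_{U'}\Omega$ with the following properties.
\begin{enumerate}
\item $\cA/\lambda=F_*\cO_X$, and $\cA$ is Azumaya for $\lambda\ne0$.
\item On every chart, $\cA$ and $\cW$ are \'etale locally isomorphic, by isomorphisms reducing to the identity modulo $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Hamiltonian reduction as in \cite{BFG}. The bundles underlying points of $X$ lie in an open substack $Q/GL_r$ of $\Bun$, where $Q$ is smooth and scalars act trivially. Put $\sG=PGL_r$, with Lie algebra $\fg$ and Frobenius kernel $\sG_1$. Let $\mu\colon T^*Q\to\fg^*$ be the moment map. An open subset $Z\subset\mu^{-1}(0)$ is a $\sG$-torsor over $X$, and $\mu$ is smooth along $Z$.

For $\xi\in\fg$, let $\hat\xi\in\cD_Q$ be the corresponding vector field. The element $\hat\xi^p-\lambda^{p-1}\widehat{\xi^{[p]}}$ is the central function $\mu_\xi'$. So $\cD_Q/\cD_Q\fg$ restricts to a sheaf $\cN$ on $Z'\times\bA^1$. Modulo $\lambda$, its Chevalley--Eilenberg complex is the Koszul complex of $\mu$. Hence $\cN$ has no $\lambda$-torsion and $\cN/\lambda=F_*\cO_Z$. In particular $\cN$ is locally free near $\lambda=0$.

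We will use the following observation twice.
\begin{itemize}
\item[$(*)$] Let a vector bundle carry an $\cO$-linear restricted action of $\fg$. Suppose that at $\lambda=0$ it is $F_*$ of a $\sG_1$-equivariant line bundle on a $\sG$-torsor. Then near $\lambda=0$ its invariants form a vector bundle and commute with reduction modulo $\lambda$.
\end{itemize}
Indeed, $\sG_1$ acts freely, so the fibers at $\lambda=0$ are projective over the restricted enveloping algebra $u(\fg)$. Hence the bundle is projective over $u(\fg)\otimes\cO$ nearby.

The algebra $\cN^{\fg}=\cEnd_{\cD_Q}(\cN)^{\mathrm{op}}$ is $\sG'$-equivariant, so it descends to an algebra $\cA$ on $X'\times\bA^1$. By $(*)$, $\cA$ is locally free near $\lambda=0$ and reduces to $F_*\cO_X$. Since $X\to U$ is proper, both $\cN$ and $\cA$ are locally free over a suitable $\Omega$. For $\lambda\neq0$, the algebra $\cN^\fg$ is then opposite to the endomorphisms of an $\cO$-locally free module over an Azumaya algebra. This proves (1), and also (2) where $\lambda\ne0$.

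To prove (2) near $\lambda=0$, put $\Lambda=S\times_XZ$. Map it to $T^*Q\times T^*C^n$, changing the sign of the covector in the second factor. The first component is unramified, and $\Lambda$ has half the dimension of the target. By Lemma~\ref{charts}(1), $\theta$ pulls back to zero.

Choose \'etale coordinates $u_i$ on $Q\times C^n$, with dual coordinates $v_i$. After replacing some pairs $(u_i,v_i)$ by $(v_i,-u_i)$, we may assume that the $u_i$ are \'etale coordinates near a given point of $\Lambda$. This substitution is an automorphism of the Weyl algebra compatible with $p$-th powers, and it changes $\theta$ by an exact form. So on $\Lambda$ we have $v_i=\partial_i\phi$ for a function $\phi$.

Let $u_i$ act on $\cV=F_*\cO_\Lambda[\lambda]$ by multiplication, and $v_i$ by $\lambda\partial_i+\partial_i\phi$. Jacobson's formula gives
\[
(\lambda\partial_i+\partial_i\phi)^p=(\partial_i\phi)^p+\lambda^{p-1}\partial_i^p\phi=(\partial_i\phi)^p .
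\]
Thus the center acts through $\cO_{\Lambda'}$, and $\cV$ is a $(\cD_Q,\cW)$-bimodule deforming $\cO_\Lambda$.

Since $\mu$ vanishes on $\Lambda$, the operators $\hat\xi/\lambda$ are defined on $\cV$ and give a restricted action of $\fg$. Modulo $\lambda$ they satisfy the Leibniz rule for functions from $T^*Q$, and these generate $\cO_\Lambda$ over $\cO_{\Lambda'}$. So $\cV/\lambda$ is a $\sG_1$-equivariant line bundle. By $(*)$, $\cV^\fg$ is an $(\cA,\cW)$-bimodule deforming a line bundle on $\Lambda/\sG_1=S\times_{S'}\Lambda'$.

Restrict it along an \'etale local section of $\Lambda'\to S'$, and lift a generator of that line bundle. The lift generates the bimodule freely on each side, which gives the required isomorphism.
\end{proof}

\subsection{The kernel on the Hodge family}
For $e\in\mathbb Z$, put $\cZ=\cX\times_{B'\times\bA^1}\cY_e$. Let
\[
\rho=F\times\mathrm{id}\colon X\times_B\cM_{e^+}\to\cZ|_{\lambda=0}.
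\]
This is a finite universal homeomorphism.

\begin{prop}\label{kernel}
There is a coherent $\cA$-module $\cP$ on $\cZ$, twisted by a gerbe from $\cX$ and without $\lambda$-torsion, with the following properties.
\begin{enumerate}
\item Let a neutral $\sigma$ be given on a scheme \'etale over $\Omega\setminus\{\lambda=0\}$. Over this scheme, the isomorphism of Lemma~\ref{neutral} identifies $\cP$ with $\cE\otimes P'_{d,e}$. Here $\cE$ is a twisted bundle of rank $p^n$ on the first factor, and $\cA=\cEnd\,\cE$.
\item There is a twisted line bundle $\cL$ on $X$ such that $\cP/\lambda\cong\rho_*(\cL\otimes P_{d,e^+})$ on the open set where $P_{d,e^+}$ is MCM. In particular $\cP$ is MCM at the points of this set.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Local models.} The universal $\lambda$-connection $E$ is a $\cD_C$-module, hence a sheaf on $T^*C'\times\cY_e$. For a chart $S$, put
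\[
\cP_S=\bigotimes_iz_i'^*E\otimes\bigotimes_jE_j^{k_j}\qquad\text{on }S'\times_{B'}\cY_e .
\]
Here $E_j\subset E_{x_j}$ is the eigenline of the $p$-curvature with the simple eigenvalue $w'_j$. This is a $\cW$-module, and it is MCM by Lemma~\ref{charts}(3).

Formula \eqref{chartP} gives $\cP_S/\lambda=\rho_*s^*P_{d,e^+}$. For $\lambda\ne0$ write $E=\sigma\otimes F^*G$. As a sheaf on $\Sigma'$, this is the tensor product of $G$ with the rank $p$ bundle $\sigma$, which splits $\cD_C$. So \eqref{chartP} also gives $\cP_S=\cE_S\otimes s'^*P'_{d,e}$ with $\cW=\cEnd\,\cE_S$.

By Proposition~\ref{quant}(2), we obtain such $\cA$-modules \'etale locally over $\cX^\circ=X^{\circ\prime}\times_{U'}\Omega$.

\emph{Gluing.} Let $\cP_1,\cP_2$ be two local models over a scheme $O$ \'etale over $\cX^\circ$. By \eqref{functions}, the direct image of $\cHom_\cA(\cP_1,\cP_2)$ to $O\setminus\{\lambda=0\}$ is a line bundle, locally equal to $\cHom_\cA(\cE_1,\cE_2)$. As $O$ is smooth, this line bundle is trivial locally on $O$. After shrinking $O$ we thus get an isomorphism $u\colon\cP_1[\lambda^{-1}]\to\cP_2[\lambda^{-1}]$.

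We may assume that the divisor $\lambda=0$ is empty or irreducible. Multiply $u$ by a power of $\lambda$ so that it is regular, and nonzero modulo $\lambda$, at the generic point of this divisor. Its reduction there is a nonzero endomorphism of the rank one sheaf $P$, so it is invertible. Then $u$ is an isomorphism in codimension one. Both modules are MCM, so it is an isomorphism everywhere. The same argument shows that $u$ is unique up to a unit on $O$.

The local models therefore glue to a module $\cP^\circ$ twisted by a $\Gm$-gerbe on $\cX^\circ$. This gerbe extends to $\cX$ by purity: on a regular scheme, $H^2(-,\Gm)$ is unchanged by passing to a big open subset \cite[Theorem 6.1]{Ce}.

\emph{Extension.} Let $j$ be the inclusion of the preimage of $\cX^\circ$ in $\cZ$, and put $\cP=j_*\cP^\circ$. The complement of this open set has codimension at least $3$, also in the fiber $\lambda=0$. Hence $\cP$ and $R^1j_*\cP^\circ$ are coherent, by the finiteness theorem of \cite[VIII]{SGA2}.

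By the local descriptions and \eqref{functions}, the formulas in (1) and (2) hold over $\cX^\circ$ for some $\cE$ and $\cL$. The line bundle $\cL$ extends to $X$. The bundle $\cE$ corresponds to a twisted line bundle under Morita equivalence, so it extends too. Since $P'$ is reflexive, (1) follows.

Finally, $(R^1j_*\cP^\circ)/\lambda$ embeds in $R^1j_*(\cP^\circ/\lambda)$. The latter vanishes wherever $P_{d,e^+}$ is MCM, because the complement has codimension at least $3$. At such points $R^1j_*\cP^\circ=0$ by Nakayama's lemma. So $\cP/\lambda=j_*(\cP^\circ/\lambda)$ there, which is (2).
\end{proof}

\section{Fourier--Mukai duality across the singular fibers}

\begin{thm}\label{classical}
Let $(U,d)$ and $(U,e)$ be admissible. Then $P_{d,e}$ is MCM on $M_d|_U\times_UM_e|_U$ and flat over both factors. It is the kernel of an equivalence
\[
D^b(M_e|_U)_{-d}\xrightarrow{\ \sim\ } D^b(M_d|_U)_e,
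\]
where the subscripts denote weights.
\end{thm}

\subsection{Specialization}
Let $\eta\in U$ be a point whose closure has dimension $a$, and let $\eta'=F(\eta)$. Then
\begin{equation}\label{insep}
[k(\eta):k(\eta')]=p^a .
\end{equation}
The spectrum of the discrete valuation ring $k(\eta')[\lambda]_{(\lambda)}$ maps to $\Omega$. Denote its generic point by $\tilde\eta$. A neutral $\sigma$ exists on an \'etale neighborhood of $\tilde\eta$. That neighborhood is smooth over $B'$, so passing to it changes neither lengths nor degrees.

On a proper scheme over this ring, the specialization map $\mathrm{sp}$ on cycles preserves intersection numbers with line bundles. We bound its coefficients as follows. Let $H$ be a finitely generated module over a Noetherian local ring whose maximal ideal contains $\lambda$. If $H/\lambda$ has finite length, then
\begin{equation}\label{length}
\sum_\gamma\len(H_\gamma)\len(\cO_{\overline\gamma}/\lambda)\le\len(H/\lambda),
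\end{equation}
where $\gamma$ runs over the generic points of the one-dimensional components of $\supp H$. Indeed, the difference of the two sides is the length of the kernel of $\lambda$ on $H$.

\subsection{Integral spectral curves}

\begin{prop}\label{cmint}
The sheaf $P$ is MCM over $\Bint$.
\end{prop}

\begin{proof}
Suppose not. The loci where the $P_{d,e}$ fail to be MCM are closed and periodic in $(d,e)$. So the union of their images in $\Bint$ is closed. Let $\eta$ be the generic point of one of its components, and $a$ the dimension of that component. Since $P$ is invertible over $B^\sm$, we have $a<n$. Let $\delta$ be the largest dimension of the fiber over $\eta$ of any of these loci, and put $\ell=3n-a-\delta$.

Let $w$ be the generic point of a $\delta$-dimensional subvariety of $(M_d\times_BM_e)_\eta$. The local ring of $M_d\times_BM_e$ at $w$ has dimension $\ell$, and $P$ is MCM on its punctured spectrum $S_w$. Thus
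\[
m(w)=\sum_{i=1}^{\ell-2}\len H^i(S_w,P)
\]
is finite. It vanishes exactly when $P$ is MCM at $w$. (Here and below we pass to strict henselizations to split the gerbes.) Put $\Gamma_{d,e}=\sum m(w)[\overline w]$. For $i+j=\delta$, put
\[
\gamma_{ij}=\max_{d,e}\ \deg_{k(\eta)}\bigl(\Theta_1^i\Theta_2^j\cdot\Gamma_{d,e}\bigr),
\]
where $\Theta_1,\Theta_2$ come from the two factors. These numbers are nonnegative. They are not all zero, because $\Theta_1+\Theta_2$ is ample. The symmetry of $P$ gives $\gamma_{ij}=\gamma_{ji}$.

Let $\widetilde\Gamma$ be the cycle defined in the same way by $\cP$ on the fiber of $\cZ$ over $\tilde\eta$. By Proposition~\ref{kernel}(1), a choice of $\sigma$ identifies it with the base change of $p^n\Gamma'_{d,e}$. We claim that
\begin{equation}\label{cycles}
\mathrm{sp}\,\widetilde\Gamma\le\rho_*\Gamma_{d,e^+}.
\end{equation}

Let $w$ be a point as above for the pair $(d,e^+)$, and let $A$ be the local ring of $\cZ$ at $\rho(w)$. It has dimension $\ell+1$. Let $\Xi\subset\Spec A$ be the union of the closed point with the closure of the non-MCM locus of $\cP[\lambda^{-1}]$. By the choice of $\eta$ and $\delta$, the set $\Xi$ has dimension at most one, and its curves come from the components of $\widetilde\Gamma$. By Proposition~\ref{kernel}(2), outside $\Xi$ the sheaf $\cP$ is MCM and $\cP/\lambda\cong\rho_*P$.

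For $1\le i\le\ell-2$, the module $H^i=H^i(\Spec A\setminus\Xi,\cP)$ is therefore finitely generated \cite[VIII]{SGA2}. The long exact sequence embeds $H^i/\lambda$ in $H^i(S_w,P)$. Applying \eqref{length} and summing over $i$ proves \eqref{cycles}.

Now intersect \eqref{cycles} with the $i$-th power of the polarization of $X'$ and the $j$-th power of that of $Y_e$. On the left use Lemma~\ref{theta}. On the right use \eqref{insep} and $F^*\Theta'=p\Theta$. We get
\[
p^{n+j}\deg\bigl(\Theta_1^i\Theta_2^j\cdot\Gamma_{d,e}\bigr)\le p^{a+i}\deg\bigl(\Theta_1^i\Theta_2^j\cdot\Gamma_{d,e^+}\bigr).
\]
Hence $p^{n+j}\gamma_{ij}\le p^{a+i}\gamma_{ij}$. By symmetry we can choose $i\le j$ with $\gamma_{ij}>0$. Then $n\le a$, a contradiction.
\end{proof}

An MCM sheaf whose support is equidimensional over a smooth base is flat over that base. So over $\Bint$ the sheaf $P$ is flat over both factors.

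\subsection{Arbitrary spectral curves}

\begin{prop}\label{cm}
Let $d$ be prime to $N$ and $X=M_d$. Then $P$ is MCM on $X\times_B\cM$.
\end{prop}

We first extract a local statement from Proposition~\ref{cmint}. Let $\mathbb V$ be the smooth variety of pairs $(Z,A)$ with $Z\in\Hilb^m(\bA^2)$ and $A\in\Mat_N(\cO_Z)$. Let $J\subset\mathbb V$ be defined by $\det A=0$. On the open subset of $J$ where $A$ has corank one at every point of $Z$, we have the line bundle $\det\Gamma(\operatorname{coker}A)$. Let $\mathcal J$ be its direct image to $J$.

\begin{lem}\label{local}
At a point of $J$ with $A=y-\varphi(x)$, where $\varphi(x)$ is a matrix of functions of the first coordinate, $\mathcal J$ is a coherent Cohen--Macaulay $\cO_{\mathbb V}$-module of codimension $m$.
\end{lem}

\begin{proof}
Take a smooth plane curve $C_1$ of large degree. Use an \'etale coordinate near finitely many of its points to view $Z$ as a subscheme of $T^*C_1$. One-forms on $C_1$ can have arbitrary $m$-jets at these points and an arbitrary $1$-jet at one more point. So the trivial bundle has a Higgs field that has the same $m$-jets as $\varphi$, and whose characteristic polynomial is Eisenstein at the extra point. Its spectral curve is integral.

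Let $X_1$ be a small \'etale neighborhood of this Higgs bundle in its moduli space, with the universal bundle trivialized near the chosen points. Near the given point, consider the map
\[
(Z_1,\varphi_1,u,v)\mapsto\bigl(Z_1,\,u(y-\varphi_1)v\bigr)\in\mathbb V,
\]
where $Z_1\in\Hilb^m(T^*C_1)$, $\varphi_1\in X_1$ and $u,v\in GL_N(\cO_{Z_1})$. It is smooth. Indeed, every matrix over $\cO_Z$ can be divided by $y-\varphi$ with a remainder independent of $y$, and every such remainder is a variation of $\varphi_1$.

The preimage of $J$ is smooth over $I=\{(Z_1,G_1):Z_1\subset\Sigma_{h(G_1)}\}$. The relative Hilbert scheme of a family of integral planar curves is flat over the base and a local complete intersection, of relative dimension $m$ \cite{AIK}. So $I$ has codimension $m$, and the locus where $G_1$ is invertible is big in it.

Let $\cO(Z_1)$ be the dual of the ideal of $Z_1$. Pull $P$ back along $(Z_1,G_1)\mapsto(G_1,\cO(Z_1))$. By Proposition~\ref{cmint} for $C_1$, the result is flat over the relative Hilbert scheme with MCM fibers, so it is MCM. For invertible $G_1$ we have
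\begin{equation}\label{norm}
\langle G_1,\cO(Z_1)\rangle=\det\Gamma(G_1|_{Z_1})\otimes\det\Gamma(\cO_{Z_1})^{-1}.
\end{equation}
Hence the pullbacks of $P$ and $\mathcal J$ agree up to a line bundle, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cm}]
For $G\in\cM(k)$, let $r(G)$ be the least number of generators of its generic fiber as a $k(C)[y]$-module. We show by induction on $r(G)$ that $P$ is MCM at all points of $X\times_B\{G\}$.

Let $r(G)=1$. After twisting by a line bundle from $C$, we may assume that $H^1(G)=0$ and that some section generates $G$ generically. Dualizing the section gives $G=\cO(Z)$ for a subscheme $Z$ of finite length $m$. Pairs consisting of such a sheaf and such a section form an open subset of the relative Hilbert scheme. It is smooth over $\cM$, of dimension $(2n-1)+\chi(G)=n+m$.

Its fiber product $I$ with $X$ over $B$ thus has codimension $m$ in the smooth variety $\Hilb^m(T^*C)\times X$. Locally, $I$ is the preimage of $J$ under $(Z,\varphi)\mapsto(Z,y-\varphi)$. By Lemma~\ref{local}, $\mathcal J$ has a local free resolution of length $m$. By the acyclicity lemma its pullback is still a resolution, so the pullback of $\mathcal J$ is MCM on $I$. By \eqref{norm} it agrees with the pullback of $P$ on a big open subset, up to a line bundle defined on $I$. Both are reflexive, so $P$ is MCM.

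For the inductive step we may work on $C'$. Let $G$ be a Higgs bundle on $C'$ with $r=r(G)>1$. Choose a neutral $\sigma\in T_1$ over $h(G)$, and put $E=\sigma\otimes F^*G$. At the generic point of $C'$, differential operators act on $\sigma$ through the full algebra of $p\times p$ matrices over $\cO_{\Sigma'}$. So $\sigma^{\oplus p}$ is cyclic there, and $E$ is generically generated by $\lceil r/p\rceil<r$ sections as a $\cD$-module.

Filter $E$ by the subbundles generically spanned by the derivatives of order at most $i$ of these sections. The Rees construction gives a map $\bA^1\to\cY_e$, where $G\in\cM'_e$. It sends $\lambda\neq0$ to $(E,\lambda\nabla)$, and it sends $0$ to a Higgs bundle $G_0$ with $r(G_0)<r$.

By induction and Proposition~\ref{kernel}(2), $\cP$ is MCM at all points above $G_0$. Since $\cX\to\Omega$ is proper, the same holds above $(E,\lambda\nabla)$ for general $\lambda$. Under the rescaled $\sigma$, which extends to an \'etale neighborhood, this point corresponds to $G$ with its Higgs field multiplied by $\lambda^p$. Proposition~\ref{kernel}(1) and the scaling invariance of $P'$ finish the induction.
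\end{proof}

This proves the Cohen--Macaulay and flatness assertions of Theorem~\ref{classical}.

\subsection{Orthogonality}
Keep the hypotheses of Theorem~\ref{classical}. Restrict all moduli spaces to $U$, and put $X=M_d$. For $y\in M_e$, view $P_y$ as a twisted sheaf on $X$.

\begin{prop}\label{orth}
If $y_1\ne y_2$, then $\Ext^*_X(P_{y_1},P_{y_2})=0$.
\end{prop}

\begin{proof}
For any integer $f$, let $P_1,P_2$ be the two pullbacks of $P_{d,f}$ to $X\times\cM^\sst_f\times\cM_f^\sst$. Let $K_f$ be the derived direct image of $R\cHom(P_1,P_2)$ to $\cM^\sst_f\times\cM^\sst_f$. It depends only on $f$ modulo $N$. Its cohomology sheaves are coherent, vanish in negative degrees, and are supported on the fiber product over $U$. Over $B^\sm$ they are supported on the diagonal, by Mukai's theorem \cite{Mu}.

Call an irreducible closed subset \emph{vertical} if it does not dominate $U$. The fibers of $K_e$ are the complexes $R\mathrm{Hom}_X(P_{y_1},P_{y_2})$. So $K_e$ is perfect, of Tor-amplitude $[0,2n]$, on a smooth variety of dimension $4n$. Every component of its support therefore has dimension at least $2n$; compare \cite{BM}. If the proposition fails, one of these components is vertical.

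\emph{Choice of a cycle.} Let $i$ be the least integer such that, for some $f$, the image of $\supp\mathcal H^i(K_f)$ in $M_f\times M_f$ has a vertical component of dimension at least $2n$.

A representation $W$ of $GL_N\times GL_N$, applied to the two fibers $V_x$, gives a vector bundle on each of our products. Let $\cR_f$ be the direct image of $\mathcal H^i(K_f)\otimes W$ to $M_f\times M_f$. Endomorphisms of a semistable object act faithfully on $V_x$. So the frame bundle of $V_x$ is an algebraic space, and it is affine over $M_f$ by Serre's criterion \cite{Al}. We can therefore choose $W$ so that the component just found lies in $\supp\cR_f$. Fix this $W$ for all $f$.

Let $m\ge2n$ be the largest dimension of a vertical component of any $\supp\cR_f$. Choose one of dimension $m$. Let its generic point lie over $\eta\in U$, and put $a=\dim\overline\eta<n$ and $\delta=m-a$. Then $\delta>a$.

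Let $w\in M_f\times_UM_f$ be any point over $\eta$ with $m$-dimensional closure. It does not lie on the diagonal, which is irreducible of dimension $2n$ and dominates $U$. By the choice of $m$, the sheaf $\cR_f$ has finite length at $w$. By the choice of $i$, the sheaf $\mathcal H^{i-1}(K_f)$ vanishes above a neighborhood of $w$. Put
\[
\Gamma_f=\sum_w\len(\cR_{f,w})[\overline w],\qquad \gamma=\max_f\ \deg_{k(\eta)}\bigl((\Theta_1+\Theta_2)^\delta\cdot\Gamma_f\bigr)>0,
\]
where $\Gamma_f$ is a $\delta$-cycle on the fiber over $\eta$.

\emph{Degeneration.} Restrict $\cY_f$ to $\Omega$. Let $\cP_1,\cP_2$ be the two pullbacks of $\cP$ to $\cX\times_{\bA^1}\cY_f^\sst\times_{\bA^1}\cY_f^\sst$. Let $\mathcal K$ be the derived direct image of $R\cHom_\cA(\cP_1,\cP_2)$ to the last two factors. Let $\widetilde\cR$ be the direct image of $\mathcal H^i(\mathcal K)\otimes W$ to $Y_f\times_{\bA^1}Y_f$.

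Choose $\sigma$ on an \'etale neighborhood of $\tilde\eta$. The complex $R\cHom_\cA(\cP_1,\cP_2)$ is supported on the triple fiber product over $\Omega$. By \'etale excision we may compute it using this neighborhood in all three factors. The bundle $\cE$ of Proposition~\ref{kernel}(1) then cancels by Morita equivalence. Also $E_x\cong V_x$, once $\sigma$ is trivialized above $x$. Hence the $\delta$-cycle $\widetilde\Gamma$ of $\widetilde\cR$ over $\tilde\eta$ is identified with the base change of $\Gamma'_f$.

At $\lambda=0$, Proposition~\ref{kernel}(2) applies everywhere, by Propositions~\ref{cmint} and~\ref{cm}. The line bundle $\cL$ cancels, so the cone of $\lambda$ on $\mathcal K$ is $K_{f^+}$. Let $w$ be a point as above for $f^+$. Above a neighborhood of $w$ we get an exact sequence
\[
0\to\mathcal H^i(\mathcal K)\xrightarrow{\ \lambda\ }\mathcal H^i(\mathcal K)\to\mathcal H^i(K_{f^+}).
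\]
Direct image is left exact, so $\widetilde\cR/\lambda$ embeds in the direct image of $\cR_{f^+}$ at $w$. By \eqref{length}, $\mathrm{sp}\,\widetilde\Gamma$ is at most the direct image of $\Gamma_{f^+}$.

Take degrees, using Lemma~\ref{theta} on both factors and \eqref{insep}. Maximizing over $f$ gives $p^\delta\gamma\le p^a\gamma$. This contradicts $\delta>a$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{classical}]
Let $\Phi$ be the functor with kernel $P$. The canonical bundles of $U$, $M_d$ and $M_e$ are trivial. So the right adjoint $\Psi$ has kernel $P^\vee[n]$, and $\Psi\Phi$ has kernel $K_e[2n]$, up to the order of the factors.

By Proposition~\ref{orth}, $K_e$ is supported on the diagonal $\Delta$, which has codimension $2n$. By the acyclicity lemma, $K_e[2n]$ is a Cohen--Macaulay sheaf. It equals $\cO_\Delta$ over $B^\sm$ and has no embedded points. So it is an MCM module of rank one on the smooth variety $\Delta$, that is, a line bundle. The unit $\cO_\Delta\to K_e[2n]$ is nonzero at every point $y$, because it is adjoint to the identity of $P_y\neq0$. It is therefore an isomorphism, and $\Phi$ is fully faithful.

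The sheaf $P^\vee$ is also MCM. For $x_1,x_2\in M_d$, duality on $M_e$ gives
\[
\Ext^*(P^\vee_{x_1},P^\vee_{x_2})=\Ext^*(P_{x_2},P_{x_1}).
\]
Applying Proposition~\ref{orth} with $d$ and $e$ exchanged, we see in the same way that $\Psi$ is fully faithful. So $\Phi$ and $\Psi$ are inverse equivalences.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Outline of the argument}
We use three facts from \cite{T}, each proved there for all $p>2$.

\begin{enumerate}
\item[(T1)] (\cite[\S\S2.5--2.6, \S5.5, Appendix A]{T}.) For smooth $Z$, the sheaf $\Omega^1_Z/d\cO_Z$ is a vector bundle on $Z'$. A line bundle with connection has an \emph{extended curvature}, a section of this sheaf, which is additive and compatible with pullback. Those of extended curvature $\alpha$ are the splittings of a gerbe $\gD(\alpha)$ on $Z'$. Those of extended curvature zero are the Frobenius pullbacks.

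The determinant bundle $\cL_{\det}$ on $\Loc$ has fiber $\sD(E\otimes\kappa)$, for a fixed power $\kappa$ of $\omega$, and carries a connection. Let $\tilde\theta$ be its extended curvature. Then $\gD_c=\gD(c\tilde\theta)$ on the smooth locus. The ordinary curvature is a symplectic form. For this form the fibers of $h_p$ over smooth spectral curves are Lagrangian, and so are the fibers of $q\colon\Loc\to\Bun$ over simple bundles.

\item[(T2)] (\cite[\S5.3, \S\S5.5--5.6]{T}.) On the part of $T_1\times_{B'}T_c$ where one factor is invertible, consider the line bundle with connection
\[
\cL_{\ker}=\mathsf a^*\cL_{\det}\otimes\mathrm{pr}_1^*\cL_{\det}^{-1}\otimes\mathrm{pr}_2^*\cL_{\det}^{-1}.
\]
There is a one-form $\beta$ on $B'$ with two properties. First, $h_p^*\beta$ vanishes on the fibers of $q$ over simple bundles. Second, if $\beta=0$, then over smooth spectral curves the extended curvature satisfies
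\begin{equation}\label{curv}
\widetilde{\mathrm{curv}}(\cL_{\ker})=c\,\mathrm{pr}_1^*\tilde\theta+c^{-1}\mathrm{pr}_2^*\tilde\theta .
\end{equation}
(The Frobenius twist of $\beta$ is called $\beta_0'$ in \cite{T}.)

\item[(T3)] (\cite[\S\S5.2--5.4]{T}.) If \eqref{curv} holds, then $\cL_{\ker}$ defines a splitting $\cQ$ of $\gD_c\boxtimes\gD_{1/c}$. Locally over the locus of smooth spectral curves, the two torsors can be trivialized and the two gerbes split so that $\cQ$ becomes the Poincar\'e bundle or its inverse.
\end{enumerate}

The size of $p$ enters \cite{T} only through the transversality lemma of \S5.6, which is used to show that $\beta=0$. We first replace that step. We then identify the extension of $\cQ$, locally over the whole base, with the kernel of Theorem~\ref{classical}.

\subsection{The extended curvature identity}

\begin{prop}\label{identity}
Identity \eqref{curv} holds over smooth spectral curves for every odd $p$ and every $C$.
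\end{prop}

\begin{proof}
Both sides are defined in families of curves \cite[Appendix A]{T}, and their difference is a section of a vector bundle. Ordinary curves are dense in moduli, so we may assume that $C$ is ordinary. We show that then $\beta=0$.

Work with bundles of degree zero and smooth spectral curves. The vector field symplectically dual to $h_p^*\beta$ is tangent to the fibers of $h_p$. So it is the infinitesimal translation by a class
\[
\xi(b)=\sum_{i=0}^{N-1}\xi_i(b)y^i\in H^1(\Sigma'_b,\cO)=\bigoplus_{i=0}^{N-1}H^1(C',\omega'^{-i})\,y^i .
\]
By (T1) and (T2) it is also tangent to the fibers of $q$. For a point $(E,\nabla,\psi)\in T_t$ above $b$, with $t\neq0$ and $E$ simple, this says that
\begin{equation}\label{vertical}
\sum_iF^*\bigl(t^i\xi_i(t\cdot b)\bigr)\psi^i=0\quad\text{in }H^1(C,\cEnd E).
\end{equation}
Suppose that $\xi\ne0$. Then, for some integer $m$,
\[
t^i\xi_i(t\cdot b)=t^m\bigl(\xi_i^0(b)+O(t)\bigr)\quad\text{for all }i,
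\]
where the $\xi^0_i$ are rational in $b$ and not all zero.

Let $(V,\varphi)$ be the generic point of the degree zero part of $T_0=\cM'$. By Lemma~\ref{flat}, $V$ is a generic bundle of degree zero, hence simple. The map
\[
F^*\colon R\Gamma(C',\cEnd V)\to R\Gamma(C,\cEnd F^*V)
\]
is an isomorphism for the trivial bundle, since $C$ is ordinary. So it is an isomorphism for $V$. In particular $F^*V$ is simple, and the spaces $H^1(\cEnd E)$ form a vector bundle near this point of the smooth family $T^\reg$. We may thus divide \eqref{vertical} by $t^m$ and set $t=0$. This gives
\[
\sum_i\xi^0_i(b)\varphi^i=0\quad\text{in }H^1(C',\cEnd V).
\]
Hence, for generic $b$, the nonzero invariant vector field $\xi^0(b)$ on $\Pic^\nu(\Sigma'_b)$ kills every rational function pulled back from the stack of bundles.

For $L\in\Pic^{g-1}(C')$, the divisor $\vartheta_L=\{H^0(V\otimes L)\ne0\}$ on $\Pic^\nu(\Sigma'_b)$ is a translate of the theta divisor. Choose general $L_1,\dots,L_4$ with $L_1\otimes L_2\cong L_3\otimes L_4$. The four translates are distinct, since pullback from $\Pic^0(C')$ has finite kernel. The corresponding ratio of determinantal sections is a rational function pulled back from the stack of bundles, with divisor
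\[
\vartheta_{L_1}+\vartheta_{L_2}-\vartheta_{L_3}-\vartheta_{L_4}.
\]
It has a simple zero along $\vartheta_{L_1}$, so $\xi^0(b)$ is tangent to that divisor. But the stabilizer of a principal polarization is trivial as a group scheme. This contradiction shows that $\xi=0$. Since $h_p$ is smooth over smooth spectral curves, $\beta=0$.
\end{proof}

\subsection{Extension of the kernel}
Let $T_t^\natural$ be the union of $T_t^\reg$ and the stable locus. Put
\[
\mathcal U=(T_1^\natural\times_{B'}T_c^\reg)\cup(T_1^\reg\times_{B'}T_c^\natural).
\]
This stack is smooth, and its part over smooth spectral curves is dense. By Proposition~\ref{identity}, identity \eqref{curv} holds on all of $\mathcal U$. So $\cQ$ is defined on $\mathcal U'$. The open set $\mathcal U$ meets the fiber product of the stable loci of $T_{1,d}$ and $T_{c,e}$ in a big open subset. Let $\overline\cQ$ be the direct image of $\cQ$ to the Frobenius twist of this fiber product, taken over $U'$.

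Choose a connected scheme $O$ \'etale over $U'$ with neutral objects $\sigma_1\in T_1(O)$ and $\sigma_2\in T_c(O)$. Such schemes cover $U'$, by Lemma~\ref{neutral}. Over $O$ both factors are identified with $\cM'$. Over $O'$ we can thus compare $\cQ$ with the second Frobenius twist $P''$.

\begin{lem}\label{compare}
Locally on $O$, the sheaf $\overline\cQ$ is the tensor product of $P''_{d,e}$ with twisted line bundles of weight zero from the two factors.
\end{lem}

\begin{proof}
The restrictions $\cQ(-,\sigma_2)$ and $\cQ(\sigma_1,-)$ are twisted line bundles on the entire stable loci. They have weight zero, since tensoring with a neutral object preserves Euler characteristics. The combination
\[
\cQ_0=\cQ\otimes\cQ(-,\sigma_2)^{-1}\otimes\cQ(\sigma_1,-)^{-1}\otimes\cQ(\sigma_1,\sigma_2)
\]
is an untwisted line bundle, and $F^*\cQ_0$ is the same combination formed from $\cL_{\ker}$. It suffices to identify $\cQ_0$ with $P''$ on the big open set where both arguments are invertible.

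Let $\cV$ be the direct image of $\sigma_1\otimes\sigma_2\otimes\kappa$ to $\Sigma'$, a vector bundle of rank $p$. At $(G_1,G_2)$, the fiber of $F^*\cQ_0$ is
\[
\sD(\cV\otimes G_1\otimes G_2)\otimes\sD(\cV\otimes G_1)^{-1}\otimes\sD(\cV\otimes G_2)^{-1}\otimes\sD(\cV).
\]
Locally on $O$, the bundle $\cV$ has a filtration with invertible quotients. By bimultiplicativity each quotient contributes $\langle G_1,G_2\rangle$. Hence $F^*\cQ_0\cong(P')^{p}=F^*P''$, and the line bundle $R=\cQ_0\otimes(P'')^{-1}$ satisfies $R^p\cong\cO$. In particular $R$ descends to the moduli spaces.

By (T3), $\cQ_0\cong(P'')^{\pm1}$ on the geometric generic fiber, since the normalization removes external products. The sign is positive, because $R$ is torsion and $P''$ is not. So $R$ is trivial on the geometric generic fiber. It is then trivial on the generic fiber, which is proper and geometrically integral.

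Thus $R=\cO(D)$ for a divisor $D$ none of whose components dominates $O'$. The principal divisor $pD$ is the divisor of a function that is invertible on the generic fiber, and such a function comes from $O'$. Our open set is smooth over $O'$, so prime divisors of $O'$ pull back to reduced divisors. It follows that $D$ itself is pulled back from $O'$. Hence $R$ is trivial locally on $O'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{compare} and Theorem~\ref{classical}, both $\overline\cQ$ and its dual $\overline\cQ^\vee$ are MCM and flat over the two factors. The sheaf $\overline\cQ$ has weights $(e,d)$ and is twisted by $\gD_c\boxtimes\gD_{1/c}$. By (T1) we have $\gD_{1/c}^{-1}=\gD_{-1/c}$ on the stable locus. So $\overline\cQ^\vee$ is the kernel of a functor
\[
\mathcal C_c(d,e)_U\to\mathcal C_{-1/c}(e,-d)_U ,
\]
which is adjoint, up to a shift, to the functor with kernel $\overline\cQ$.

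The unit and counit of this adjunction are maps of kernels, and their formation commutes with \'etale base change on $U''$. By Lemma~\ref{compare} and Theorem~\ref{classical}, they are isomorphisms \'etale locally. Hence they are isomorphisms, and the functor is an equivalence. Over $B^\sm$ its kernel is $\cQ^{-1}$, the kernel of \cite{T}.
\end{proof}

\begin{thebibliography}{dCMSZ}

\bibitem[AIK]{AIK} A. Altman, A. Iarrobino, S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo, 1976), 1--12.

\bibitem[Al]{Al} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).

\bibitem[A1]{A} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

\bibitem[A2]{A2} D. Arinkin, \emph{Irreducible connections admit generic oper structures}, arXiv:1602.08989.

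\bibitem[Ba]{Ba} H. Bass, \emph{On the ubiquity of Gorenstein rings}, Math. Z. 82 (1963).

\bibitem[BB]{BB} R. Bezrukavnikov, A. Braverman, \emph{Geometric Langlands correspondence for $\cD$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).

\bibitem[BFG]{BFG} R. Bezrukavnikov, M. Finkelberg, V. Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory 10 (2006).

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).

\bibitem[BM]{BM} T. Bridgeland, A. Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. 11 (2002).

\bibitem[Ce]{Ce} K. \v Cesnavi\v cius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019).

\bibitem[CZ]{CZ} T.-H. Chen, X. Zhu, \emph{Non-abelian Hodge theory for algebraic curves in characteristic $p$}, Geom. Funct. Anal. 25 (2015).

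\bibitem[dCMSZ]{dCMSZ} M. A. de Cataldo, D. Maulik, J. Shen, S. Zhang, \emph{Cohomology of the moduli of Higgs bundles via positive characteristic}, arXiv:2105.03043.

\bibitem[dCZ]{dCZ} M. A. de Cataldo, S. Zhang, \emph{Projective completion of moduli of $t$-connections on curves in positive and mixed characteristic}, Adv. Math. 401 (2022).

\bibitem[Gr]{Gr} M. Groechenig, \emph{Moduli of flat connections in positive characteristic}, Math. Res. Lett. 23 (2016).

\bibitem[HZ]{HZ} A. Fernandez Herrero, S. Zhang, \emph{Semistable non abelian Hodge theorem in positive characteristic}, arXiv:2310.09923.

\bibitem[La]{La} A. Langer, \emph{Moduli spaces of semistable modules over Lie algebroids}, arXiv:2107.03128.

\bibitem[LP]{LP} Y. Laszlo, C. Pauly, \emph{On the Hitchin morphism in positive characteristic}, Int. Math. Res. Not. (2001).

\bibitem[Li]{Li} M. Li, \emph{Construction of the Poincar\'e sheaf for higher genus curves}, arXiv:1801.02993.

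\bibitem[MRV]{MRV} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fourier--Mukai and autoduality for compactified Jacobians II}, Geom. Topol. 23 (2019).

\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, \emph{Multiplicative decomposition theorem via deformation quantizations}, arXiv:2612.10076.

\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem[PT]{PT} T. P\u adurariu, Y. Toda, \emph{The Dolbeault geometric Langlands conjecture via limit categories}, arXiv:2508.19624.

\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[To]{To} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type $A$ groups beyond the elliptic locus}, arXiv:2606.28878.

\bibitem[T]{T} R. Travkin, \emph{Quantum geometric Langlands correspondence in positive characteristic: the $GL_N$ case}, Duke Math. J. 165 (2016); arXiv:1110.5707.

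\end{thebibliography}

\end{document}
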